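\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title{On the dimension of rotated sum sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A80 (Primary) 28A78 (Secondary)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\Pd}{\dim_{\mathrm{p}}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
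\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
I prove that if $A,B\subset\R^d$, $d\geq 2$, are non-empty Borel sets, then
\[ \Hd(A+gB)\geq\min\{\Hd A+\Hd B,\,d\} \]
for almost every $g\in O(d)$. Equality holds if one of the sets is Ahlfors--David regular. This settles the dimension version of Mattila's problem on rotated sums, a companion of Falconer's distance problem. As a consequence, if $d\geq3$, then three or more sets of positive dimension, whose dimensions add up to more than $d$, have a sum of positive Lebesgue measure after almost any independent rotations.
\end{abstract}

\maketitle

\section{Introduction}

Falconer's distance problem \cite{Fa} asks whether a compact set $K\subset\R^d$ with $\Hd K>d/2$ must span a set of distances of positive length. Orponen \cite{Or} used entropy to prove a packing dimension version of this for Ahlfors--David regular sets in the plane. The full statement was established in 2026 \cite{OAI}; see also \cite{BIY,ILL}.

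The problem has a close relative of the same age: how large is the \emph{rotated sum set} $A+gB$, when $g$ is drawn from the Haar measure $\theta$ on $O(d)$? The two questions meet in the identity
\[ \int\|\mu\ast g\nu\|_2^2\,d\theta(g)=c\int_0^\infty\sigma_\mu(r)\sigma_\nu(r)\,r^{d-1}\,dr,\qquad \sigma_\mu(r):=\int_{S^{d-1}}|\hat\mu(re)|^2\,de. \]
For $\mu=\nu$, the right hand side is Mattila's integral \cite{Ma3}, whose finiteness gives a distance set of positive length; see also \cite{GILP}.

The question on sums comes from Mattila's work on intersections \cite{Ma1,Ma2}, since $A\cap(gB+z)\neq\emptyset$ exactly when $z\in A-gB$. If dilations are allowed along with rotations, the dimensions add up as expected, by theorems of Kahane \cite{Ka} and Mattila \cite{Ma1}. For rotations alone, the two results below are the best that I know. In both, $A,B\subset\R^d$ are non-empty Borel sets.

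\begin{thm}[Mattila \cite{Ma2}]\label{mattila}
If $\Hd A+\Hd B>d$ and $\Hd A>(d+1)/2$, then $A+gB$ has positive Lebesgue measure for almost every $g\in O(d)$.
\end{thm}

\begin{thm}[Mattila \cite{Ma4}, using Wolff \cite{Wo} and Du--Zhang \cite{DZ}]
For almost every $g\in O(d)$, one has $\Hd(A+gB)\geq\min\{\Hd A+\beta,d\}$, where $\beta$ is the larger of $\min\{\Hd B,(d-1)/2\}$ and $(1-1/d)\Hd B$.
\end{thm}

These theorems leave a gap when both dimensions lie between $(d-1)/2$ and $(d+1)/2$. For two sets of dimension $d/2$, they give $d-1/2$ in place of $d$. The main result closes the gap.

\begin{thm}\label{main}
Let $d\geq2$, and let $A,B\subset\R^d$ be non-empty Borel sets. Then
\[ \Hd(A+gB)\geq\min\{\Hd A+\Hd B,\,d\} \]
for almost every $g\in O(d)$. Moreover, for every $\epsilon>0$, the set of $g$ for which this inequality fails by more than $\epsilon$ has Hausdorff dimension strictly less than $\dim O(d)$.
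\end{thm}

The bound is optimal, and it yields positive measure as soon as there are enough summands.

\begin{cor}\label{regular}
If $\Hd B=\Pd B$, for instance if $B$ is Ahlfors--David regular, then equality holds in Theorem \ref{main} for almost every $g$.
\end{cor}

\begin{cor}\label{several}
Let $j\geq3$ if $d\geq3$, and $j\geq4$ if $d=2$. Let $A_1,\dots,A_j\subset\R^d$ be Borel sets of positive dimension with $\sum_i\Hd A_i>d$. Then $g_1A_1+\dots+g_jA_j$ has positive Lebesgue measure for almost every $(g_1,\dots,g_j)\in O(d)^j$.
\end{cor}

I do not prove that $A+gB$ has positive measure whenever $\Hd A+\Hd B>d$. That statement, and with it Mattila's intersection problem proper, is not settled here.

In the plane, the Elekes--Sharir correspondence \cite{ES,GK} turns a pair of points into a line in $\R^3$. Theorem \ref{main} then follows quickly from the Kakeya theorem of Wang and Zahl \cite{WZ}, as experts may well have noticed. The work is in the case $d\geq3$. I cut the group of rigid motions into random three-dimensional slices, and apply the Kakeya theorem in each. If Theorem \ref{main} fails, many slices contain planes with too many lines. Such a plane corresponds to an isometry whose graph carries a large part of $A\times B$. An entropy argument with reflections shows that these graphs essentially merge into a single one, which carries more mass than a product set allows. The use of an extremal exponent and the greedy selection of planks are taken from the Kakeya literature, in particular \cite{WZ}.

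Section \ref{prelim} collects the tools, Section \ref{mainProof} proves Theorem \ref{main}, and Section \ref{further} proves the corollaries.

\begin{definition}[Notation]
Hausdorff and packing dimension are denoted by $\Hd$ and $\Pd$. I write $k:=\dim O(d)=\binom d2$, and $O(d)$ carries a bi-invariant metric. The reflection in the hyperplane $n^\perp$, $n\in S^{d-1}$, is $R_n$. For a subspace $V$, the orthogonal projections to $V$ and $V^\perp$ are $\pi_V$ and $\pi_V^\perp$, and $O(V)\subset O(d)$ is the subgroup fixing $V^\perp$ pointwise. The invariant probability measure on $2$-dimensional subspaces is $\gamma$. The angle $\angle$ is always an angle between lines, and $\|m\|$ is the total mass of a measure $m$.
\end{definition}

\section{Preliminaries on entropy, reflections and tubes}\label{prelim}

\begin{definition}[Entropy at scale $\delta$]
Partition $O(d)$ and $S^{d-1}$ into Borel \emph{cells}, each of diameter at most $\delta$ and containing a ball of radius $\gtrsim\delta$. If $X$ is a random element of one of these spaces, $\bH(X)$ is the Shannon entropy of the cell of $X$, divided by $\log(1/\delta)$. Random points of $\R^{2d}$ will take finitely many values, and they are not discretised. Conditional entropy $\bH(X|Y)$ and mutual information $\bI(X;Y|Z)$ are defined with the same conventions.
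\end{definition}

Besides the chain rule and the data processing inequality, I use three standard facts. Here $o(1)\to0$ as $\delta\to0$.

\begin{lemma}\label{facts}
\begin{itemize}
\item[(i)] If the cell of $X$ leaves $O(1)$ possibilities for the cell of $Y$, then $\bH(Y|X)=o(1)$.
\item[(ii)] If $Y_1,\dots,Y_M$ are conditionally independent given a finitely valued $X$, then $\bI(X;Y_1,\dots,Y_M)\leq\sum_j\bI(X;Y_j)$.
\item[(iii)] Let $X,Y$ be finitely valued, and let $\calB(y)$ be sets with $\PP(X\in\calB(y))\leq\delta^c$ for all $y$. If $\PP(X\in\calB(Y))\geq1/2$, then $\bI(X;Y)\geq c/2-o(1)$.
\end{itemize}
\end{lemma}

Write $\hull(u_1,\dots,u_N):=\{\sum c_iu_i:|c_i|\leq1\}$.

\begin{lemma}\label{hullLemma}
If $u_0,\dots,u_N$ are exchangeable random vectors in $\R^{2d}$, then $\PP(u_0\notin\hull(u_1,\dots,u_N))\leq2d/(N+1)$.
\end{lemma}

\begin{proof}
Among the $N+1$ vectors, choose a basis of their span with maximal volume. By Cramer's rule, all the other vectors lie in the hull of this basis. So at most $2d$ vectors lie outside the hull of the rest, and the claim follows by symmetry.
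\end{proof}

\subsection{Two lemmas on reflections}

Let $d\geq3$. The first lemma adapts an argument of Kaimanovich and Vershik \cite{KV}.

\begin{lemma}\label{KVlemma}
Fix $v\neq0$. Let $\tau$ be a random element of $O(d)$, and let $n$ be uniform on $S^{d-1}\cap v^\perp$ and independent of $\tau$. Then
\[ \bH(\tau)\geq\binom{d-1}2-(d-1)\,\bI(n;R_n\tau)-o(1), \]
where $o(1)$ depends only on $\delta$ and $d$.
\end{lemma}

\begin{proof}
Let $n_1,\dots,n_{d-1}$ be independent copies of $n$, independent of $\tau$. Put $\tau_0:=\tau$ and $\tau_j:=R_{n_j}\tau_{j-1}$. By Lemma \ref{facts}(i) and independence,
\[ \bH(\tau_j)-\bH(\tau_{j-1})=\bI(n_j;\tau_j)+o(1). \]
Now $\tau_j=R_{n'_{j-1}}\cdots R_{n'_1}(R_{n_j}\tau)$, where $n'_i:=R_{n_j}n_i$. The vectors $n_i'$ are independent of $(n_j,\tau)$, so data processing gives $\bI(n_j;\tau_j)\leq\bI(n;R_n\tau)+o(1)$.

It remains to bound $\bH(\tau_{d-1})$ from below. The map $(n_1,\dots,n_{d-1})\mapsto R_{n_{d-1}}\cdots R_{n_1}$ is real analytic on a connected manifold. By the Cartan--Dieudonn\'e theorem, its image is a component of $O(v^\perp)$. So it is a submersion almost everywhere, and the product has an absolutely continuous law on $O(v^\perp)$. The product is independent of $\tau$, whence $\bH(\tau_{d-1})\geq\binom{d-1}2-o(1)$.
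\end{proof}

The second lemma says that a random reflection undoes an arbitrary choice made along a circle.

\begin{lemma}\label{smoothing}
Let $V$ be a $2$-dimensional subspace, and let $g\mapsto\tau(g)\in O(V)g$ be a Borel map. Let $g\in O(d)$ and $n\in S^{d-1}$ be uniform and independent. Then $\PP(R_n\tau(g)\in\calE)\lesssim\theta(\calE)^{1/2}$ for all Borel sets $\calE\subset O(d)$.
\end{lemma}

\begin{proof}
Condition on the $3$-dimensional space $U$ spanned by $V$ and $n$. The conditional law of $n$ has bounded density on the unit sphere of $U$, so one may take $n$ uniform on that sphere. Write $g=g'g''$, with $g'\in O(U)$ and $g''\in O(d)$ uniform and independent, and fix $g''$.

The element $\tau(g)(g'')^{-1}$ lies in $O(V)g'$. Hence its law $\rho$ on $O(U)\cong O(3)$ gives mass $\lesssim r^2$ to balls of radius $r$. The product of two independent uniform reflections of $\R^3$ has density $c/\sin(\phi/2)$ on $SO(3)$, where $\phi$ is the angle of rotation. Therefore $R_n\tau(g)(g'')^{-1}$ has a density on $O(U)$ whose squared $L^2$-norm is
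\[ \lesssim\iint\dist(\tau,\tau')^{-1}\,d\rho(\tau)\,d\rho(\tau')\lesssim1. \]
Apply Cauchy--Schwarz, and average over $g''$ and $U$.
\end{proof}

\subsection{A weighted Kakeya estimate}

The one deep input is the following result, see \cite[Theorem 1.2 and Corollary 1.10]{WZ}.

\begin{thm}[Wang--Zahl]\label{WZthm}
For every $\epsilon>0$ there is $K\geq1$ such that the following holds for small $\delta>0$. Let $\mathbb T$ be a set of $\delta$-tubes in the unit ball of $\R^3$, and let $N\geq1$. Assume that every $a\times b\times2$ prism contains at most $Nab\delta^{-2}$ of the tubes. If $Y(T)\subset T$ and $|Y(T)|\geq\lambda|T|$ for all $T\in\mathbb T$, then
\[ \Big|\bigcup_{T\in\mathbb T}Y(T)\Big|\geq\delta^\epsilon\lambda^KN^{-1}\delta^2\,\#\mathbb T. \]
\end{thm}

Below, a \emph{line} is a map $\ell(h)=\alpha+h\beta$ from $[0,1]$ to $\C$ with $|\alpha|,|\beta|\leq2$, identified with its graph in $\R^3$. For $\delta\leq a\leq b\leq1$, an \emph{$a\times b$ plank} is the set of lines with $\alpha\in\alpha_0+\mathcal R$ and $\beta\in\beta_0+\mathcal R$, where $\mathcal R\subset\C$ is an $a\times b$ rectangle centred at $0$.

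\begin{cor}\label{weighted}
For every $\epsilon>0$ there is $K\geq1$ such that the following holds for small $\delta>0$. Let $\{\ell_p\}_{p\in S}$ be finitely many lines with weights $m(p)$, such that every $a\times b$ plank has weight at most $\Delta ab$. Let $Y(p)\subset[0,1]$ have measure at least $\lambda$, and let $E$ contain the $\delta$-neighbourhood of $\{(\ell_p(h),h):p\in S,\ h\in Y(p)\}$. Then
\[ m(S)\leq\delta^{-\epsilon}\lambda^{-K}\Delta|E|. \]
\end{cor}

\begin{proof}
If $m(S)\leq\Delta\delta^2$, it suffices to use one line. Otherwise, draw $\lceil m(S)/(\Delta\delta^2)\rceil$ lines independently, with probabilities proportional to their weights. An $a\times b$ plank receives at most $2ab\delta^{-2}$ of them in expectation. By Chernoff's inequality and a union bound over a net of $\delta^{-O(1)}$ planks, there is an outcome in which every plank receives $\lesssim\log(1/\delta)ab\delta^{-2}$ lines.

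Passing to essentially distinct tubes costs another logarithm. The lines contained in an $a\times b\times2$ prism are covered by $O(1)$ planks of comparable dimensions. Now apply Theorem \ref{WZthm}, after a dilation by an absolute constant.
\end{proof}

\section{Proof of the main theorem}\label{mainProof}

I first prove a single-scale statement. The passage to Hausdorff dimension is in Section \ref{hausdorff}.

Fix $s,t\geq0$ with $s+t=d$. A measure $m=\mu\times\nu$ on $\R^d\times\R^d$ is \emph{$\delta$-admissible} if $\mu,\nu$ are finitely supported in the closed unit ball, and
\[ \mu(B(x,r))\leq r^s,\qquad\nu(B(x,r))\leq r^t,\qquad x\in\R^d,\ r\geq\delta. \]
Thus $\|m\|\leq1$, and the mass is allowed to be very small. For $p=(x,y)$, let $m_p$ be the translate of $m$ by $-p$. Put
\[ \Gamma(g,r):=\{(v,w)\in\R^d\times\R^d:|v-gw|\leq r\}. \]
So $m_p(\Gamma(g,r))$ is the mass of the pairs $(x',y')$ for which $x'-gy'$ is within $r$ of $x-gy$.

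\begin{thm}\label{discrete}
For every $\epsilon>0$ there is $\eta>0$ such that, for all small $\delta$ and all $\delta$-admissible $m$,
\[ (m\times\theta)\{(p,g):m_p(\Gamma(g,\delta))>\delta^{d-\epsilon}\}\leq\delta^\eta\|m\|. \]
\end{thm}

By symmetry, I assume $t\geq d/2$.

\subsection{An extremal counterexample}

The conclusion of Theorem \ref{discrete} is trivial for $\epsilon=d$. Let $D\in[0,d]$ be the infimum of those $\epsilon$ for which it holds, and assume that $D>0$. Then there is a sequence of scales $\delta\to0$, with $\delta$-admissible measures $m$, such that
\begin{equation}\label{lower}
m_p(\Gamma(g,\delta))\gtrapprox\delta^{d-D}
\end{equation}
on a set of pairs $(p,g)$ of measure $\gtrapprox\|m\|$. From now on $\delta$ runs through this sequence. The notation $X\lessapprox Y$ means $X\leq\delta^{-o(1)}Y$, where $o(1)$ is uniform in all the auxiliary parameters.

The definition of $D$ also supplies upper bounds at all scales.

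\begin{lemma}\label{upper}
For every $\epsilon>0$ there is $\eta>0$ such that the following holds for small $\delta$. Outside a set of $(p,g)$ of measure $\delta^\eta\|m\|$,
\[ m_p(\Gamma(g,r)\cap\{|v|\leq b\})\leq\delta^{-\epsilon}r^{d-D}b^D,\qquad\delta\leq r\leq b\leq2. \]
\end{lemma}

\begin{proof}
It suffices to treat each of the $O(\log^2(1/\delta))$ dyadic pairs $(r,b)$, with $\epsilon/2$ in place of $\epsilon$. On the set in question $|w|\leq2b$, so its mass is $\lesssim b^d$. This is enough if $r\geq\delta^{\epsilon/(4d)}b$.

Otherwise, tile $\R^d$ by cubes of side $b$, and let $P^*$ be the ball of radius $Cb$ concentric with a cube $P$. For two cubes $P,Q$, rescale $\mu|_{P^*}$ and $\nu|_{Q^*}$ to the unit ball, and multiply them by $(Cb)^{-s}$ and $(Cb)^{-t}$. The product is $r/(Cb)$-admissible. Apply the conclusion of Theorem \ref{discrete} with exponent $D+\epsilon/4$, which is valid for some $\eta_0>0$. It gives the required bound for $p\in P\times Q$, outside a set of measure $\delta^{\eta_0\epsilon/(4d)}\mu(P^*)\nu(Q^*)$. Finally, $\sum_{P,Q}\mu(P^*)\nu(Q^*)\lesssim\|m\|$.
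\end{proof}

Let $\epsilon\to0$ slowly along the sequence. Then \eqref{lower} and the bounds of Lemma \ref{upper}, with $\delta^{-o(1)}$ in place of $\delta^{-\epsilon}$, hold together on a set of measure $\gtrapprox\|m\|$. Fix $(p,g)$ in this set, and draw a plane $V$ from $\gamma$. For a vector $u\neq0$,
\[ \gamma\{V:|\pi_V^\perp u|\leq2\delta\}\lesssim(\delta/|u|)^{d-2},\qquad\gamma\{V:|\pi_Vu|\leq b\}\lesssim(b/|u|)^2. \]
Decompose dyadically in $|v-gw|$ and in $|v|$, respectively, and use Markov's inequality. For at least half of the planes $V$, one obtains
\begin{equation}\label{U1}
m_p\{|\pi_V(v-gw)|\leq2a,\ |\pi_V^\perp(v-gw)|\leq2\delta\}\lessapprox\delta^{d-2}(a^{2-D}+\delta^{2-D})
\end{equation}
for all $\delta\leq a\leq1$, and
\begin{equation}\label{U2}
m_p(\Gamma(g,r)\cap\{|\pi_Vv|\leq b\})\lessapprox r^{d-D}(b^D+b^2)
\end{equation}
for all $\delta\leq r\leq b\leq1$. Let $\calG$ be the set of triples $(p,g,V)$ so obtained. They satisfy \eqref{lower}, \eqref{U1} and \eqref{U2}, and $(m\times\theta\times\gamma)(\calG)\gtrapprox\|m\|$.

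\subsection{Heavy graphs}

By Lemma \ref{upper}, the $\delta$-neighbourhood of the graph of a typical rotation has $m_p$-mass $\lessapprox\delta^{d-D}$. The next proposition finds many graphs which are heavier by a factor of $\delta^{-1}$.

\begin{proposition}\label{heavy}
There are $\bar\delta\lessapprox\delta$ and a set of triples $(p,g_0,V)$ of measure $\gtrapprox\|m\|$ with the following property. For each triple, there are $\tau\in O(V)g_0$ and a probability measure $\kappa$ such that
\begin{itemize}
\item[(i)] $\kappa$ is supported on $\Gamma(\tau,\bar\delta)$, and $|v|\gtrapprox1$ on its support;
\item[(ii)] $\kappa\lessapprox\delta^{D+1-d}m_p$;
\item[(iii)] $\kappa\{\angle(v,L)\leq r\}\lessapprox r$ for all lines $L$ through $0$ and all $r\geq\delta$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $V$, $g_0\in O(d)$ and $z\in V^\perp$, and identify $V$ with $\C$. For $h\in[0,1]$, let $g_h$ be $g_0$ followed by the rotation of $V$ which multiplies by $(1+ih)/(1-ih)$. For $p=(x,y)$ in the support of $m$, define the line
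\[ \ell_p(h):=(1-ih)\,\pi_V(x-g_hy)=\pi_V(x-g_0y)-ih\,\pi_V(x+g_0y). \]
The vector $\pi_V^\perp(x-g_hy)$ does not depend on $h$. Let $S$ consist of those $p$ for which it is within $\delta$ of $z$, and define $S^*$ in the same way with $2\delta$. For $p\in S$, put
\[ Y(p):=\{h\in[0,1]:(p,g_h,V)\in\calG\}. \]

In this proof, $\EE$ denotes integration against $dz\,d\theta(g_0)\,d\gamma(V)$. Since $g_h$ is Haar distributed for each $h$,
\[ \EE\,m(S^*)\sim\delta^{d-2}\|m\|,\qquad\EE\sum_{p\in S}m(p)|Y(p)|\gtrapprox\delta^{d-2}\|m\|. \]
So, for some $\lambda\gtrapprox1$, the set $S':=\{p\in S:|Y(p)|\geq\lambda\}$ satisfies $\EE\,m(S')\gtrapprox\delta^{d-2}\|m\|$.

Let $E\subset\R^3$ be the $\delta$-neighbourhood of $\{(\ell_p(h),h):p\in S,\ h\in Y(p)\}$. If $p\in S$ and $p'-p\in\Gamma(g_h,\delta)$, then $p'\in S^*$ and $|\ell_{p'}(h)-\ell_p(h)|\leq2\delta$. By \eqref{lower}, every point of $E$ is therefore within $O(\delta)$ of lines from $S^*$ of total weight $\gtrapprox\delta^{d-D}$. Integration gives
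\begin{equation}\label{volume}
|E|\lessapprox\delta^{2-d+D}m(S^*).
\end{equation}

\emph{Selecting planks.} Fix $\epsilon>0$, and set $\Delta:=\delta^{d-2-D+2\epsilon}$. As long as some $a\times b$ plank $W$ contains remaining lines of $S'$ of weight greater than $\Delta ab$, remove these lines and call their family $S_W$. By Corollary \ref{weighted} and \eqref{volume}, the lines left at the end have weight $\lessapprox\delta^\epsilon m(S^*)$. So, for small $\delta$, the families $S_W$ account for at least half of $\EE\,m(S')$. Letting $\epsilon\to0$ slowly, one may take $\Delta\gtrapprox\delta^{d-2-D}$. All these choices can be made measurably.

Fix one of the families $S_W$. For each $h$, the points $\ell_p(h)$, $p\in S_W$, lie in $O(b/a)$ grid squares of side $a$. Call $(p,h)$ \emph{popular} if the square containing $\ell_p(h)$ receives weight at least $c\lambda(a/b)m(S_W)$ from $S_W$ at height $h$. If $c$ is small, the unpopular pairs have $(m\times dh)$-measure at most $\lambda m(S_W)/4$. Hence, for at least half of the weight of $p\in S_W$, the set
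\[ Y'(p):=\{h\in Y(p):(p,h)\text{ is popular}\} \]
has measure at least $\lambda/2$. Call such $p$ \emph{retained}. Given $(p,g_0,V)$, the vectors $z$ with $p\in S$ have measure $\sim\delta^{d-2}$. So the triples $(p,g_0,V)$ which are retained for some $z$ have measure $\gtrapprox\|m\|$. These are the triples in the statement. Fix one, together with $z$ and $W$.

\emph{The plank is thin.} For $h\in Y'(p)$, let $X_h$ be the set of $p'-p$, where $p'\in S_W$ and $\ell_{p'}(h)$ lies in the same square as $\ell_p(h)$. Then
\[ m_p(X_h)\gtrapprox\delta^{d-2-D}a^2, \]
and $X_h$ is contained in the set in \eqref{U1}, with $g=g_h$. Thus $\delta^{-D}a^2\lessapprox a^{2-D}+\delta^{2-D}$. Since $D>0$, this forces $a\lessapprox\delta$. So $X_h\subset\Gamma(g_h,\bar\delta)$ for some $\bar\delta\lessapprox\delta$. By \eqref{U2}, there is $b_0\gtrapprox1$ such that the points with $|\pi_Vv|\leq b_0$ carry at most half of the mass of $X_h$. Delete them. It remains true that $m_p(X_h)\gtrapprox\delta^{d-D}$.

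\emph{The plank is a graph.} Let $e\in V$ be a unit vector along the short side of the rectangle defining $W$, and put $n_0:=ie$. If $p'\in S_W$ and $p'-p=(v,w)$, then the formula for $\ell_p$ gives
\[ |(v-g_0w)\cdot e|\leq a,\qquad|(v+g_0w)\cdot n_0|\leq a,\qquad|\pi_V^\perp(v-g_0w)|\leq2\delta. \]
Hence, after enlarging $\bar\delta$, every $X_h$ lies in $\Gamma(\tau,\bar\delta)$, where $\tau:=R_{n_0}g_0$. Define
\[ \kappa:=\frac1{|Y'(p)|}\int_{Y'(p)}\frac{m_p|_{X_h}}{m_p(X_h)}\,dh. \]
Then (i) holds.

Note that $g_h\tau^{-1}=R_{n_h}$, where $n_h:=e^{i\arctan h}n_0$. For $(v,w)\in X_h$, the vector $v$ is within $\bar\delta$ of both $g_hw$ and $\tau w$, so $|v\cdot n_h|\lesssim\bar\delta$. Since $|\pi_Vv|\geq b_0$, knowing the line spanned by $v$ up to an angle $r\geq\delta$ confines $h$ to a set of measure $\lessapprox r$. This proves (iii). It also shows that a given point belongs to $X_h$ only for $h$ in a set of measure $\lessapprox\delta$, which proves (ii).
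\end{proof}

If $d=2$, the proof of Theorem \ref{discrete} ends here. Indeed, admissibility gives $m_p(\Gamma(\tau,\bar\delta))\lessapprox\delta^t\leq\delta$, and then (i) and (ii) give $1\lessapprox\delta^D$, a contradiction. From now on, $d\geq3$.

\subsection{Two points of a heavy graph are almost independent}

Fix $\epsilon>0$. Below, $O(\epsilon)$ has a constant depending only on $d$, and it absorbs $o(1)$ terms. By Proposition \ref{heavy}, Lemma \ref{upper} and Markov's inequality, one can fix $p$ and $V$ with two properties. First, the set $\mathcal A$ of those $g_0$ to which Proposition \ref{heavy} applies has $\theta(\mathcal A)\gtrapprox1$. Second, with $\sigma:=m_p$, the set
\[ \calE:=\{g:\sigma(\Gamma(g,\delta^{1-\epsilon}))>\delta^{d-D-(d+2)\epsilon}\} \]
has $\theta(\calE)\leq\delta^\eta$, for some $\eta=\eta(\epsilon)>0$.

Now consider the following random variables.
\begin{itemize}
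\item Draw $g_0$ uniformly from $\mathcal A$, and let $\tau(g_0)$ and $\kappa$ be as in Proposition \ref{heavy}. Let $\tau$ be a fixed representative of the cell containing $\tau(g_0)$.
\item Draw $q=(v,w)$ from $\kappa$.
\item Draw $n$ uniformly from $S^{d-1}\cap v^\perp$, and put $g:=R_n\tau$.
\end{itemize}
The law of $q$ given $\tau$ is a mixture of the measures $\kappa$, so it satisfies (i)--(iii), with a larger $\bar\delta$. Since $R_nv=v$, also $q\in\Gamma(g,\bar\delta)$. Since $g_0\in O(V)\tau(g_0)$ and $O(V)$ is one-dimensional,
\begin{equation}\label{tauMass}
\PP(\tau=\tau')\lessapprox\delta^{k-1}\quad\text{for all }\tau'.
\end{equation}

Although $\tau$ is atypical, $g$ is not:

\begin{lemma}\label{typical}
With probability $1-o(1)$, the cell of $g$ is within $O(\delta)$ of a point outside $\calE$.
\end{lemma}

\begin{proof}
Let $\tilde n$ be uniform in the cell of $n$. Then $R_{\tilde n}\tau(g_0)$ is within $O(\delta)$ of $g$, so it suffices to show that $\PP(R_{\tilde n}\tau(g_0)\in\calE)\to0$. Given $v$, the density of $\tilde n$ is $\lesssim\delta^{-1}$, and it is supported on a band of width $O(\delta)$ around $v^\perp$. Two such bands at angle $\omega$ meet in measure $\lesssim\delta^2/\max\{\omega,\delta\}$. Hence the density $\varphi$ of $\tilde n$ given $g_0$ satisfies, by (iii),
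\[ \int\varphi^2\lesssim\iint\frac{d\kappa\,d\kappa}{\max\{\angle(v,v'),\delta\}}\lessapprox1. \]
By Cauchy--Schwarz and Lemma \ref{smoothing}, the probability in question is $\lessapprox\theta(\calE)^{1/4}\leq\delta^{\eta/4}$.
\end{proof}

\begin{proposition}\label{independent}
Let $q'=(v',w')$ be a conditionally independent copy of $q$, given $\tau$. Then $\bI(q;q')\leq O(\epsilon)$.
\end{proposition}

\begin{proof}
For a random variable $Z$, discretised as usual, write
\[ \bJ(Z):=\frac1{\log(1/\delta)}\,\EE\log\frac{\PP(q\,|\,Z)}{\sigma(q)}. \]
Then $\bJ(Z,Z')=\bJ(Z)+\bI(q;Z'|Z)$. By (ii),
\[ \bJ(\tau)\leq d-1-D+o(1). \]
If $q$ is known to lie in a set $X$, its conditional relative entropy with respect to $\sigma$ is at least $-\log\sigma(X)\geq0$, by Jensen's inequality. Since $q\in\Gamma(g,\bar\delta)$, Lemma \ref{typical} therefore gives
\[ \bJ(g)\geq d-D-O(\epsilon). \]

The pairs $(g,n)$ and $(\tau,n)$ determine each other up to $O(1)$ cells. Also, $\bH(n|\tau,q)=\bH(n|q)=d-2+o(1)$. Consequently,
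\begin{align*}
\bI(q;n|g)&=\bJ(\tau)+\bI(q;n|\tau)-\bJ(g)+o(1)\\
&\leq\bH(n|\tau)-(d-1)+O(\epsilon).
\end{align*}
On the other hand, $\bH(g)\leq k+o(1)$, so $\bH(n|g)\geq\bH(\tau)+\bH(n|\tau)-k-o(1)$. Subtracting,
\[ d-2-\bI(n;g|q)=\bH(n|g,q)+o(1)\geq\bH(\tau)-k+d-1-O(\epsilon). \]
In other words, $\bI(n;g|q)+[\bH(\tau)-(k-1)]\leq O(\epsilon)$. The bracket is at least $-o(1)$ by \eqref{tauMass}. Hence
\[ \bI(n;g|q)\leq O(\epsilon)\qquad\text{and}\qquad\bH(\tau)\leq k-1+O(\epsilon). \]

Given $q$, the variables $n$ and $\tau$ are independent. Lemma \ref{KVlemma}, applied conditionally on $q$, yields
\[ \bH(\tau|q)\geq\binom{d-1}2-O(\epsilon). \]
Since $k-\binom{d-1}2=d-1$, it follows that $\bI(q;\tau)\leq d-2+O(\epsilon)$.

By (iii), $\angle(v,v')\geq\delta^\epsilon$ with probability $1-o(1)$. In that case, by (i), the points $q,q'$ determine $\tau^{-1}$ on the plane spanned by $v,v'$, up to an error $\delta^{1-2\epsilon}$. So $\bH(\tau|q,q')\leq\binom{d-2}2+O(\epsilon)$, and
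\[ \bI(q';\tau|q)\geq\binom{d-1}2-\binom{d-2}2-O(\epsilon)=d-2-O(\epsilon). \]
Finally, conditional independence gives $\bI(q';q)=\bI(q';\tau)-\bI(q';\tau|q)\leq O(\epsilon)$.
\end{proof}

\subsection{The contradiction}

Consider the bilinear form
\[ \langle(v,w),(v',w')\rangle:=v\cdot v'-w\cdot w'. \]
It vanishes on the graph of any element of $O(d)$, so $|\langle q,q'\rangle|\lesssim\bar\delta$ almost surely. Call a symmetric convex set $\calB\subset\R^{2d}$ \emph{null} if $|\langle u,u'\rangle|\leq C\bar\delta$ for all $u,u'\in\calB$, where $C=C(d)$ is large. Put $c:=\min\{D,1\}/3$.

\begin{lemma}\label{null}
If $\calB$ is null, then $\PP(q\in\calB)\lessapprox\delta^c$.
\end{lemma}

\begin{proof}
Fix a possible value $u=(v,w)$ of $q$. Since $|v|\gtrapprox1$, the set $\{\tau':u\in\Gamma(\tau',\bar\delta)\}$ lies within $\delta^{1-o(1)}$ of a coset of $O(d-1)$. So it meets $\lessapprox\delta^{-(k-d+1)}$ cells, and by \eqref{tauMass} it contains $\tau$ with probability $\lessapprox\delta^{d-2}$. Together with (i) and (ii), this gives
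\begin{equation}\label{lawq}
\PP(q=u)\lessapprox\delta^{D-1}\sigma(u).
\end{equation}

Suppose that all the possible values of $q$ in $\calB$ have their first components within an angle $\delta^c$ of one line. Then the lemma follows from (iii).

Otherwise, $\calB$ contains two possible values $(v_1,w_1)$ and $(v_2,w_2)$ with $\angle(v_1,v_2)\geq\delta^c$. The Gram matrices of $(v_1,v_2)$ and $(w_1,w_2)$ agree up to $O(\bar\delta)$. So $|w_1|,|w_2|\gtrapprox1$ and $\angle(w_1,w_2)\gtrsim\delta^c$. If $(v,w)$ and $(v,\tilde w)$ both lie in $\calB$, then $(0,w-\tilde w)\in2\calB$, and hence
\[ |w-\tilde w|^2\lesssim\bar\delta\qquad\text{and}\qquad|(w-\tilde w)\cdot w_i|\lesssim\bar\delta,\quad i=1,2. \]
Thus each fibre $\{w:(v,w)\in\calB\}$ is covered by $\lessapprox\delta^{-2c-(d-2)/2}$ balls of radius $\delta$. Since $\sigma$ is a translate of the product $\mu\times\nu$, and $t\geq d/2$,
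\[ \sigma(\calB)\lessapprox\delta^{t-2c-(d-2)/2}\leq\delta^{1-2c}. \]
By \eqref{lawq}, $\PP(q\in\calB)\lessapprox\delta^{D-2c}\leq\delta^c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{discrete}]
Let $N:=8d$ and $M:=64d^2$. Let $q,q_1,\dots,q_N$ be conditionally independent copies of $q$, given $\tau$. Given $q$, and independently of everything else, draw $u_1,\dots,u_M$ independently from the law of $q'$ given $q$. By Proposition \ref{independent} and Lemma \ref{facts}(ii),
\begin{equation}\label{smallInfo}
\bI(q;u_1,\dots,u_M)\leq O(\epsilon).
\end{equation}
Define
\[ \calB:=\{u\in N\cdot\hull(u_1,\dots,u_M):|\langle u,u_j\rangle|\leq C_0\bar\delta\text{ for all }j\}, \]
where $C_0$ is so large that $|\langle q,u_j\rangle|\leq C_0\bar\delta$ almost surely. This set depends only on $u_1,\dots,u_M$, and it is null with $C=NMC_0$.

The vectors $q,q_1,\dots,q_N$ are exchangeable. For each $i$, so are $q_i,u_1,\dots,u_M$, since they are independent and identically distributed given $q$. By Lemma \ref{hullLemma}, with probability at least
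\[ 1-\frac{2d}{N+1}-\frac{2dN}{M+1}\geq\frac12, \]
one has $q\in\hull(q_1,\dots,q_N)$, and $q_i\in\hull(u_1,\dots,u_M)$ for all $i$. On this event, $q\in\calB$. Lemma \ref{null} and Lemma \ref{facts}(iii) now give
\[ \bI(q;u_1,\dots,u_M)\geq c/2-o(1). \]
This contradicts \eqref{smallInfo} if $\epsilon$ is small enough in terms of $D$ and $d$. Therefore $D=0$.
\end{proof}

\subsection{Hausdorff dimension}\label{hausdorff}

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $B$ by $-B$, it suffices to study $A-gB$. Fix $\epsilon>0$. By Frostman's lemma, there are $s_0,t\geq0$ with
\[ \min\{\Hd A+\Hd B,d\}-\epsilon\leq s_0+t\leq d, \]
and compactly supported probability measures $\mu$ on $A$ and $\nu$ on $B$, such that $\mu(B(x,r))\lesssim r^{s_0}$ and $\nu(B(x,r))\lesssim r^t$. After translations and a common dilation, both are supported in $B(0,1/2)$. Let $\xi_g$ be the image of $\mu\times\nu$ under $(x,y)\mapsto x-gy$, and put $s:=d-t\geq s_0$.

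Let $\delta=2^{-j}$. Move the mass of each dyadic $\delta$-cube to its centre, and multiply $\mu$ by $\delta^{s-s_0}$. Up to a constant factor, the resulting product is $C\delta$-admissible with exponents $(s,t)$. Theorem \ref{discrete}, at scale $C\delta$, gives $\eta>0$ such that, for large $j$,
\begin{equation}\label{continuous}
(\mu\times\nu\times\theta)\{(x,y,g):\xi_g(B(x-gy,3\delta))>\delta^{s_0+t-\epsilon}\}\leq\delta^\eta.
\end{equation}

Let $\calE_j$ be the set of $g$ for which
\[ \xi_g\{z:\xi_g(B(z,\delta))>\delta^{s_0+t-\epsilon}\}>\delta^{\eta/2}. \]
By \eqref{continuous} and Markov's inequality, the $c\delta$-neighbourhood of $\calE_j$ has Haar measure at most $\delta^{\eta/2}$, for a small constant $c$. So $\calE_j$ is covered by $\lesssim\delta^{\eta/2-k}$ balls of radius $\delta$, and
\[ \Hd\limsup_{j\to\infty}\calE_j\leq k-\eta/2. \]

Let $g\notin\limsup\calE_j$. By the Borel--Cantelli lemma, $\xi_g$-almost every $z$ satisfies $\xi_g(B(z,2^{-j}))\leq2^{-j(s_0+t-\epsilon)}$ for all large $j$. The mass distribution principle gives
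\[ \Hd(A-gB)\geq s_0+t-\epsilon\geq\min\{\Hd A+\Hd B,d\}-2\epsilon. \]
This proves the second claim of the theorem. The first follows by letting $\epsilon\to0$ along a sequence.
\end{proof}

\section{Further results}\label{further}

\begin{proof}[Proof of Corollary \ref{regular}]
The set $A+gB$ is a Lipschitz image of $A\times B$, and $\Hd(A\times B)\leq\Hd A+\Pd B$; see \cite[Chapter 8]{Mat}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{several}]
Passing to subsets, assume that the sets are compact, and that $A_j$ has the smallest dimension. By Theorem \ref{main} and Fubini's theorem, for almost every $(g_1,\dots,g_{j-1})$ the compact set $A:=g_1A_1+\dots+g_{j-1}A_{j-1}$ satisfies
\[ \Hd A\geq\min\Big\{\sum_{i<j}\Hd A_i,\,d\Big\}>\frac{(j-1)d}j\geq\frac{d+1}2. \]
Since $\Hd A_j>0$, also $\Hd A+\Hd A_j>d$. Now apply Theorem \ref{mattila} to $A$ and $A_j$.
\end{proof}

\begin{remark}
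The product structure cannot be dropped from Theorem \ref{main}. The graph of $\tau\in O(d)$ has dimension $d$. Yet its image under $(x,y)\mapsto x-gy$ lies in a hyperplane for every $g$ in one of the two components of $O(d)$. In the proof, such graphs are excluded by Lemma \ref{null}, or in the plane by the observation following Proposition \ref{heavy}.
\end{remark}

\begin{remark}
The method loses a factor $\delta^{-\epsilon}$ in Theorem \ref{discrete}, as does Theorem \ref{WZthm}. Positive measure for two summands would require turning the surplus $\Hd A+\Hd B-d$ into a gain which is summable over scales. I do not know how to do this.
\end{remark}

\end{document}
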